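\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\ZZ}{{\mathcal Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\def\cqfd{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\title[Entire solutions of the thin one-phase problem]{Classification of the entire solutions of the thin one-phase problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\bigskip

{\em Abstract: we determine all entire solutions of the thin one-phase free boundary problem in the plane. No assumption is made on stability, growth, or the number of free boundary points. The positivity set of a non-trivial solution on the line is a half-line, an interval, the complement of an interval, or a periodic row of equal intervals.}

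\section{Introduction}

A free boundary problem of Bernoulli type asks for a harmonic function which vanishes on an unknown set and grows away from it at a prescribed rate. In the thin one-phase problem, introduced by L. Caffarelli, J.-M. Roquejoffre and Y. Sire \cite{crs}, this set is confined to a hyperplane. Entire solutions have been studied mostly under a minimality, stability or monotonicity hypothesis. M. Engelstein, X. Fern\'andez-Real and H. Yu remark in \cite{efy} that a full classification seems out of reach for the thin problem. In this paper, we obtain the full classification when the ambient space is the plane.

\medskip

We write $z=x+iy$. Let $u:\C\to[0,\infty)$ be continuous and even in $y$, and let
$$\Omega=\{x\in\R\,:\,u(x)>0\},\qquad E=\R\setminus\Omega.$$
The free boundary $F$ is the boundary of $\Omega$ in $\R$. The problem is
\begin{equation}
\label{eq-problem}
\left\{\begin{array}{ll}
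\Delta u=0&\mbox{ in $\C\setminus E$,}\\[1mm]
\displaystyle\lim_{x\to e,\ x\in\Omega}\frac{u(x)}{\sqrt{|x-e|}}=2&\mbox{ for all $e\in F$.}
\end{array}\right.
\end{equation}
The constant $2$ is a normalization. We actually work with stationary points of the associated energy, for which $E$ may a priori be any closed set (see Definition \ref{def-solution}). The problem is invariant by horizontal translations, by the reflection $x\mapsto -x$, and by the scalings $u(z)\mapsto u(rz)/\sqrt r$. We call these transformations and their compositions similarities.

\medskip

If $\Omega=\emptyset$ then $u=\lambda|y|$, and if $\Omega=\R$ then $u$ is constant. We call these solutions trivial. Our main result (Theorem \ref{th-classification}) is that up to similarity, a non-trivial solution is one of four explicit examples, for which

\medskip

{\em
\begin{enumerate}
\item $\Omega=(0,\infty)$,
\item $\Omega=\R\setminus[-1,1]$,
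\item $\Omega=(-1,1)$,
\item $\Omega=(-\alpha,\alpha)+\pi\Z$, where $0<\alpha<\frac{\pi}{2}$.
\end{enumerate}}

\medskip

This also solves Serrin's problem for the half-Laplacian on unbounded subsets of the line (Theorem \ref{th-serrin}). In mechanical terms, ${\rm sign}(y)\,u$ is the antiplane displacement of an elastic plane with cracks along $\Omega$. The result says that if collinear cracks under a uniform load have all their tips at the Griffith threshold, then either there is only one crack, or the cracks are equal and equally spaced.

\medskip

The proof is a study of the holomorphic function $G=2u_z$. In Section \ref{section-prelim}, we express $G^2$ in terms of $\Omega$ and treat the solutions with no linear part at infinity. For the other solutions, we prove in Sections \ref{section-separation}, \ref{section-fibers} and \ref{section-identity} that

\medskip

{\em
\begin{itemize}
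\item the distances between free boundary points are bounded from below,
\item two points of the upper half-plane at which $G$ takes the same generic value are at the same height.
\end{itemize}}

\medskip

The second statement forces periodicity as soon as $\Omega$ has two components. The examples are described in Section \ref{section-examples} and the classification is completed in Section \ref{section-classification}.

\subsection{Related works}

For the regularity theory of the thin problem, see \cite{crs,dr,ekpss}. Stable solutions are studied by X. Fern\'andez-Real and X. Ros-Oton \cite{fr}, and solutions with graphical free boundary in \cite{efy}. These papers treat higher dimensions, about which our method says nothing. M. M. Fall and S. Jarohs \cite{fj} proved the fractional version of Serrin's theorem by moving planes. It covers the classical solutions of \eqref{eq-problem} for which $\Omega$ is bounded. T. Kulczycki and J. Wszo{\l}a \cite{kw} study non-minimizing solutions of the fractional Bernoulli problem on an interval.

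\medskip

For the classical one-phase problem in the plane, M. Traizet \cite{traizet} classified the solutions of finite connectivity, and the periodic ones of finite connectivity in the quotient. He shows that $(G,G\,dz)$ is the Weierstrass data of an embedded minimal surface, and in the periodic case he applies the characterization of Scherk's surfaces by W. Meeks and M. Wolf \cite{mw}. For the thin problem, these data give a surface with an end at each free boundary point, so the uniqueness theorems for Scherk's surfaces do not apply. We use a multiplier from the proof of Lemma 1 of \cite{traizet} in Proposition \ref{prop-formula}.

\medskip

Y. Bi \cite{bi} recently removed the symmetry hypothesis from the theorem of Meeks and Wolf. The idea of detecting periodicity by summing $(\Im(z-w))^2/|z-w|^2$ over the pairs of points with the same Gauss image, and of integrating this sum by parts, is due to Bi. Section \ref{section-identity} is built on it. In \cite{bi}, the Gauss map sends the boundary of the half-plane to the boundary of its target. This fails here, since $G$ sends $E$ to a slit inside the target, and an additional term appears. The main point is that the free boundary condition gives this term the right sign (Lemma \ref{lemma-angle}). No result of \cite{bi} is used.

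\section{Preliminary remarks}
\label{section-prelim}

We denote by $\HH$ the upper half-plane, by $D_R$ the disk $|z|<R$ and by $dA$ the area element. We let
$$G=u_x-iu_y,\qquad f=G^2,\qquad g=u|_{\R}.$$

\begin{definition}
\label{def-solution}
Let $u:\C\to[0,\infty)$ be continuous, even in $y$, and harmonic in $\C\setminus E$.
\begin{enumerate}
\item $u$ is a classical solution if $E$ is a locally finite union of non-degenerate closed intervals and \eqref{eq-problem} holds.
\item $u$ is a solution if $u\in H^1_{\rm loc}(\C)$ and
\begin{equation}
\label{eq-stationary}
\int_{\C}\left(|\nabla u|^2\operatorname{div}X-2\langle\nabla u,DX\,\nabla u\rangle\right)dA+2\pi\int_{\Omega}\partial_xX_1\,dx=0
\end{equation}
for every smooth, compactly supported vector field $X=(X_1,X_2)$ with $X_2=0$ on $\R$.
\end{enumerate}
\end{definition}

Equation \eqref{eq-stationary} says that $\int|\nabla u|^2+2\pi|\Omega|$ is stationary under inner variations.

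\begin{proposition}
\label{prop-hopf}
Condition \eqref{eq-stationary} is equivalent to
\begin{equation}
\label{eq-hopf}
\int_{\C}f\,\varphi_{\bar z}\,dA=\pi\int_{\Omega}\varphi_x\,dx\qquad\mbox{for all $\varphi\in C_c^{\infty}(\C,\C)$.}
\end{equation}
Moreover, every classical solution is a solution.
\end{proposition}

Proof: With $X=X_1+iX_2$, the first integrand in \eqref{eq-stationary} is $-2\Re(fX_{\bar z})$. So \eqref{eq-stationary} follows from the real part of \eqref{eq-hopf}. Conversely, we have $f(\bar z)=\overline{f(z)}$. If $X(\bar z)=\overline{X(z)}$, then $\int fX_{\bar z}$ is real, and \eqref{eq-stationary} gives \eqref{eq-hopf} for $\varphi=X$. Such fields span $C_c^{\infty}(\C,\C)$ over $\C$.

Let $u$ be a classical solution. By reflection, $f$ is holomorphic in $\C\setminus F$. Let $a$ be the left endpoint of a component of $\Omega$. Near $t=0$, the function $u(a+t^2)$ is harmonic for $\Re t>0$, vanishes for $\Re t=0$ and is even in $\Im t$. It is therefore the real part of an odd power series in $t$ with real coefficients, which starts with $2t$ by \eqref{eq-problem}. Hence $f$ has a simple pole at $a$ with residue $1$. In the same way, the residue at a right endpoint is $-1$. This gives $u\in H^1_{\rm loc}$ and \eqref{eq-hopf}.
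\cqfd

From now on, $u$ is a non-trivial solution. By the representation of non-negative harmonic functions in a half-plane (Chapter 7 of \cite{abr}), there is $\lambda\geq 0$ such that in $\HH$,
\begin{equation}
\label{eq-poisson}
u=\lambda y+v,\qquad v(z)=\frac{1}{\pi}\int_{\R}\frac{y\,g(s)}{|z-s|^2}\,ds,
\end{equation}
and $g(s)/(1+s^2)$ is integrable. Differentiating,
\begin{equation}
\label{eq-G}
G(z)=-i\lambda-\frac{i}{\pi}\int_{\R}\frac{g(s)\,ds}{(z-s)^2},\qquad
|G+i\lambda|\leq\frac{v}{y},\qquad |G'|\leq\frac{2v}{y^2}.
\end{equation}

\begin{proposition}
\label{prop-formula}
For $z\notin\R$,
\begin{equation}
\label{eq-formula}
f(z)=-\lambda^2-\int_{\Omega}\frac{ds}{(z-s)^2}=-\lambda^2+\int_E\frac{ds}{(z-s)^2}.
\end{equation}
\end{proposition}

Proof: The function $\Phi(z)=\int_{\Omega}\left(\frac{1}{z-s}+\frac{s}{1+s^2}\right)ds$ is locally integrable in $\C$, and $\Phi_{\bar z}$ is $\pi$ times the length measure on $\Omega$. By \eqref{eq-hopf} and Weyl's lemma, the distribution $h=f-\Phi_x$ is an entire function. Off the real axis,
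$$h(z)=f(z)+\int_{\Omega}\frac{ds}{(z-s)^2},$$
and the integral has modulus at most $\pi/|y|$. Since
$$\frac{1+s^2}{|z-s|^2}\leq\frac{4(1+|z|^2)}{y^2},$$
we obtain from \eqref{eq-G} that $|h|\leq CR^4/y^4$ on the circle $|z|=R\geq1$. On this circle $|z^2-R^2|=2R|y|$. By the maximum principle, $|(z^2-R^2)^4h(z)|\leq CR^8$ in $D_R$. Hence $h$ is bounded in $D_{R/2}$ independently of $R$, so $h$ is constant. As $y\to\infty$, we have $v(iy)/y\to0$, so $h(iy)\to-\lambda^2$. This proves the first equality. The second follows from $\int_{\R}(z-s)^{-2}ds=0$.
\cqfd

Letting $z$ tend to a point of $\Omega$, we obtain
\begin{equation}
\label{eq-gprime}
g'(x)^2+\lambda^2=\int_E\frac{ds}{(x-s)^2}\leq\frac{2}{\dist(x,E)},\qquad x\in\Omega.
\end{equation}

\begin{proposition}
\label{prop-unique}
A non-trivial solution is determined by the set $\Omega$.
\end{proposition}

Proof: We claim that $\lambda^2=\inf_{x\in\Omega}\int_E(x-s)^{-2}ds$. If $\Omega$ has a bounded component, then $g'$ vanishes somewhere in it and the claim follows from \eqref{eq-gprime}. If $\Omega$ has an unbounded component, then \eqref{eq-gprime} shows that both sides are zero. So $\Omega$ determines $f$ by \eqref{eq-formula}, and hence determines $G$ in $\HH$ up to sign. Since $u\geq0$ and $u=0$ on $E$, it determines $u$.
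\cqfd

\begin{theorem}
\label{th-zero}
If $\lambda=0$, then $\Omega$ is a half-line or the complement of a non-degenerate compact interval.
\end{theorem}

Proof: If $E$ had measure zero, then $f=0$ by \eqref{eq-formula} and $u$ would be constant. So $E$ has positive measure, and $g'$ has no zero in $\Omega$ by \eqref{eq-gprime}. By Rolle's theorem, $\Omega$ has no bounded component. Hence $E$ is connected.
\cqfd

\section{Separation of the free boundary points}
\label{section-separation}

In Sections \ref{section-separation}, \ref{section-fibers} and \ref{section-identity} we assume that $\lambda>0$, and we scale $u$ so that $\lambda=1$. The letter $C$ denotes a constant which may depend on $u$.

By \eqref{eq-gprime}, the function $d=\dist(\cdot,E)$ satisfies $d\leq2$ and $|g'|\leq\sqrt{2/d}$ in $\Omega$. So each component of $\Omega$ has length $L\leq4$, and
\begin{equation}
\label{eq-gbound}
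g\leq2\sqrt{L}\quad\mbox{on that component.}
\end{equation}
In particular $0\leq v\leq4$.

\begin{theorem}
\label{th-separation}
There exists $\delta_0>0$ such that all components of $\Omega$ and of $E$ have length at least $\delta_0$.
\end{theorem}

\subsection{An auxiliary harmonic function}

Consider the measure $d\mu=({\bf 1}_E+\frac{2}{\pi}g)\,ds$ and, for $z\in\HH$, the function
$$m(z)=\int_{\R}\frac{d\mu(s)}{|z-s|^2}=\int_E\frac{ds}{|z-s|^2}+\frac{2v(z)}{y}.$$

\begin{lemma}
\label{lemma-m}
As $y\to0$, $m(x+iy)$ tends to $+\infty$ uniformly with respect to $x\in\R$.
\end{lemma}

Proof: The function $P=ym$ is positive and harmonic. Using \eqref{eq-formula} and $G+i=v_x-iv_y$, we compute
\begin{equation}
\label{eq-P}
P_y+iP_x=(f+1)+2(v_y+iv_x)=(G+i)^2.
\end{equation}
(This is a form of the Hamiltonian identity for boundary reactions, see \cite{csm}.) By \eqref{eq-G}, $|\nabla P|\leq v^2/y^2\leq P^2/(4y^2)$, so $|\nabla(1/P)|\leq1/(4y^2)$. We integrate along the polygonal path with vertices $i$, $iT$, $x+iT$, $x+i$ and let $T\to\infty$. This gives
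$$\frac{1}{P(x+i)}\leq\frac{1}{P(i)}+\frac12.$$
Hence $m(x+i)\geq c_0$ for some $c_0>0$ independent of $x$.

Let $n=-ym_y=2y^2\int|z-s|^{-4}d\mu(s)$. By \eqref{eq-poisson} and the Cauchy-Schwarz inequality,
$$v_x^2\leq\left(y\int_{\R}\frac{d\mu(s)}{|z-s|^3}\right)^2\leq\frac{mn}{2}.$$
The real part of \eqref{eq-P} then gives $m-n=P_y\leq v_x^2\leq mn/2$. After division by $m$, this reads
$$-y\,\frac{\partial}{\partial y}\left(\log m+\frac m2\right)\geq1.$$
Hence $\log m+\frac m2\geq\log(c_0/y)$ for $y\leq1$.
\cqfd

\subsection{Proof of Theorem \ref{th-separation}}

Consider a component of $\Omega$ of length $L$, and a point $c$ in it where $g'(c)=0$. By \eqref{eq-gprime}, we have for all $y>0$
$$\int_E\frac{ds}{|c+iy-s|^2}\leq\int_E\frac{ds}{(c-s)^2}=1.$$
So $|f(c+iy)|\leq2$, and \eqref{eq-gbound} gives $v(c+iy)\leq u(c+iy)\leq2\sqrt L+\sqrt2\,y$. Therefore
$$m(c+iy)\leq4+\frac{4\sqrt L}{y}.$$
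By Lemma \ref{lemma-m}, there is $y_1>0$ such that $m\geq5$ on the line $y=y_1$. We conclude that $L\geq L_0:=(y_1/4)^2$.

In particular, the components of $\Omega$ form a locally finite family. A bounded component of $E$ is an interval $[b,b+\ell]$, with $\ell\geq0$, lying between two of them. The rest of $E$ is at distance at least $L_0$ from $b$. Let $\eta=(2\ell)^{1/4}$. Then
$$\int_E\frac{ds}{|b+iy-s|^2}\leq\frac{2}{L_0}+\min\left(\frac{\ell}{y^2},\frac2y\right)\leq\frac{2}{L_0}+\eta^2y^{-3/2}.$$
By \eqref{eq-formula}, $|G(b+iy)|\leq C+\eta\,y^{-3/4}$. As $u(b)=0$, we get $u(b+iy)\leq Cy+4\eta\,y^{1/4}$. Hence
$$m(b+iy)\leq C_0+\eta^2y^{-3/2}+8\eta\,y^{-3/4},$$
where $C_0$ depends only on $L_0$. Choose $y_2>0$ such that $m\geq C_0+1$ on the line $y=y_2$. This gives a positive lower bound for $\eta$ which does not depend on the component.
\cqfd

\section{The fibers of the gradient}
\label{section-fibers}

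By Theorem \ref{th-separation} and \eqref{eq-formula}, $f$ extends to a meromorphic function in $\C$, real on $\R$, whose poles are the points of $F$. More precisely, uniformly for $e\in F$ and $|z-e|\leq\delta_0/2$,
\begin{equation}
\label{eq-pole}
f(z)=\frac{\varepsilon_e}{z-e}+O(1),
\end{equation}
where $\varepsilon_e=1$ at left endpoints and $\varepsilon_e=-1$ at right endpoints of the components of $\Omega$. We translate so that $0\in F$.

By reflection, $G|_{\HH}$ extends holomorphically across $\R\setminus F$. On the real axis, $G$ always means the value from above. It is real on $\Omega$. On the interior $\mathring E$ of $E$, \eqref{eq-G} and \eqref{eq-formula} give $G=-i\sigma$ with
\begin{equation}
\label{eq-sigma}
\sigma(x)=\left(1+\int_{\Omega}\frac{ds}{(x-s)^2}\right)^{1/2}.
\end{equation}

\subsection{Estimates for $G$}

\begin{proposition}
\label{prop-estimates}
We have $\Im G<0$ in $\HH$. Moreover, for $R\geq2$,
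\begin{equation}
\label{eq-integrals}
\int_{\HH\cap D_{3R}}y^2|G'|^2\,dA\leq CR,\qquad
\int_{\HH\cap D_{3R}}y\,|G'|\,dA\leq CR\log R.
\end{equation}
\end{proposition}

Proof: Let $\delta=\dist(z,F)$. We first check that
\begin{equation}
\label{eq-fbound}
|f(z)|\leq1+2\pi/\delta.
\end{equation}
If $|y|\geq\delta/2$, this follows from $|f|\leq1+\pi/|y|$. Otherwise, one of the sets $\Omega$, $E$ is at distance at least $\delta/2$ from $x$, and we use the corresponding integral in \eqref{eq-formula}.

By \eqref{eq-pole} and the positivity of $g$, we have in $\HH$, uniformly near the left endpoints $a$ and the right endpoints $b$ respectively,
\begin{equation}
\label{eq-Gtip}
G=(z-a)^{-1/2}+O(|z-a|^{1/2}),\qquad G=-(b-z)^{-1/2}+O(|z-b|^{1/2}),
\end{equation}
with the principal square root. Both leading terms have negative imaginary part. Together with \eqref{eq-fbound}, this shows that $\Im G$ is bounded from above in $\HH$, and that its upper limit at every point of $\R$ is non-positive. It is not constant, so it is negative by the maximum principle.

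The function $G|_{\HH}$ extends to the disk of radius $\delta$ centered at $z\in\HH$, with square $f$. By \eqref{eq-fbound} and Cauchy's estimate, $|G'|\leq C\min(\delta,1)^{-3/2}$. Since $y\leq\delta$, we have for $y\leq1$
$$y^2|G'|^2\leq C(1+\delta^{-1}),\qquad y\,|G'|\leq Cy^{-1/2}.$$
For $y\geq1$, we have $|G'|\leq8/y^2$ by \eqref{eq-G}. The points of $F$ being $\delta_0$-separated, \eqref{eq-integrals} follows.
\cqfd

We consider the fibers and the quadrants
$$\ZZ(\zeta)=\{z\in\HH\,:\,G(z)=\zeta\},\qquad Q_{\pm}=\{\zeta\,:\,\pm\Re\zeta>0,\ \Im\zeta<0\},$$
and we let $Q=Q_+\cup Q_-$.

\begin{proposition}
\label{prop-fibers}
There exists $M>1$ with the following properties.
\begin{enumerate}
\item If $\zeta\in Q_{\pm}$ and $|\zeta|\geq M$, then $\ZZ(\zeta)$ consists of one point
$$z_e(\zeta)=e\pm\zeta^{-2}+O(|\zeta|^{-4})$$
for each $e\in F$ with $\varepsilon_e=\pm1$. This point depends holomorphically on $\zeta$, and $u(z_e)=\pm2\Re(\zeta^{-1})+O(|\zeta|^{-3})$.
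\item If $\rho\geq M$, then $\ZZ(-i\rho)$ is empty.
\item For all $\zeta$ and all $R\geq2$, the set $\ZZ(\zeta)\cap D_{3R}$ has at most $CR$ points.
\end{enumerate}
\end{proposition}

Proof: By \eqref{eq-pole}, $1/f=\varepsilon_e(z-e)+O(|z-e|^2)$ is injective in a disk of fixed radius about $e$. By \eqref{eq-fbound}, $f$ is bounded outside of these disks. So if $|\zeta|\geq M$ and $M$ is large, the equation $f=\zeta^2$ has one solution $e+\varepsilon_e\zeta^{-2}+O(|\zeta|^{-4})$ in each disk, and no other. Since $1/f$ is real on $\R$, the imaginary part of this solution has the sign of $\varepsilon_e\Im(\zeta^{-2})$. As $\Im G<0$ in $\HH$, Points (1) and (2) follow. The value of $u$ is obtained by integrating \eqref{eq-Gtip}.

This also proves Point (3) when $|\zeta|\geq M$. For $|\zeta|\leq M$, we apply Jensen's formula in $D_{6R}$ to $z(f(z)-\zeta^2)$, which has modulus $1$ at the origin. Its poles contribute
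$$\sum_{e\in F,\ 0<|e|<6R}\log\frac{6R}{|e|}\leq\frac{12R}{\delta_0}.$$
Since $|f|\leq1+\pi/|y|$, the mean of the logarithm of its modulus on the circle is at most $C\log R$. Each zero in $D_{3R}$ contributes at least $\log2$.
\cqfd

\subsection{The fibers over the imaginary axis}

For $\rho>0$, let
$$E_{\rho}=\{x\in\mathring E\,:\,\sigma(x)<\rho\}.$$
This set is empty if $\rho\leq1$. Its closure does not meet $F$, because $\sigma\to\infty$ at the points of $F$. The next lemma is similar in spirit to Jensen's theorem on the non-real critical points of a real polynomial.

\begin{lemma}
\label{lemma-angle}
If $z\in\ZZ(-i\rho)$ and $t\in E_{\rho}$, then $|t-\Re z|>\sqrt3\,\Im z$. Consequently,
$$\Re\frac{1}{(z-t)^2}\geq\frac{1}{2|z-t|^2}.$$
\end{lemma}

Proof: We have $f(z)=-\rho^2$. By \eqref{eq-formula} and \eqref{eq-sigma}, the first integral below is real, equal to $\rho^2-1$, and
\begin{equation}
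\label{eq-compare}
\int_{\Omega}\frac{ds}{(s-z)^2}>\int_{\Omega}\frac{ds}{(s-t)^2}.
\end{equation}
Reality and \eqref{eq-compare} are preserved if we apply the same real translation and dilation to $z$, $t$ and $\Omega$. So we may assume that $z=i$. We have
$$\Re\frac{1}{(s-i)^2}+t\,\Im\frac{1}{(s-i)^2}=\frac{s^2+2ts-1}{(s^2+1)^2},$$
and the integral of this function over $\Omega$ is the left side of \eqref{eq-compare}. On the other hand,
$$\frac{1}{(s-t)^2}-\frac{s^2+2ts-1}{(s^2+1)^2}=\frac{(1+t^2)(3s^2-2ts+1)}{(s-t)^2(s^2+1)^2}.$$
If $t^2\leq3$, this is non-negative for all real $s\neq t$, which contradicts \eqref{eq-compare}. So the segment $[t,z]$ makes an angle less than $\pi/6$ with the real axis.
\cqfd

\section{Points with the same gradient}
\label{section-identity}

For distinct points $z,w$, let
$$q(z,w)=\frac{i\,\Im(z-w)}{z-w}.$$
Then $|q|\leq1$ and $\Re q=|q|^2$. We define a measure $\nu_1$ on pairs $(z,w)\in\HH^2$ by
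$$\int\phi\,d\nu_1=\int_Q\ \sum_{\substack{z,w\in\ZZ(\zeta)\\ z\neq w}}\phi(z,w)\,dA(\zeta),$$
the sum being over ordered pairs.

\begin{theorem}
\label{th-height}
We have $\displaystyle\int|q|^2\,d\nu_1=0$.
\end{theorem}

\subsection{An integral identity}

On $\overline{\HH}\setminus F$, consider the smooth function $N$ and the symmetric kernel $K$ given by
$$N=y\,\overline G-iu=y\,\overline{(G+i)}-iv,\qquad K(z,w)=\frac{N(z)-N(w)}{z-w}.$$
Let $z(\zeta)=x+iy$ be a local inverse of $G$. Along it, we have $\partial_{\bar\zeta}\,y=\frac i2\overline{z'}$ and $\partial_{\bar\zeta}\,u=\frac12\bar\zeta\,\overline{z'}$. Hence
\begin{equation}
\label{eq-dbarN}
\partial_{\bar\zeta}\,N(z(\zeta))=\Im z(\zeta).
\end{equation}
The function $N$ is imaginary on $\Omega$ and vanishes on $\mathring E$. At a point of $\HH$ where $G$ is imaginary, we have $N=-ip$, where
$$p(z)=u-yu_y=\frac2\pi\int_{\R}\frac{y^3g(s)}{|z-s|^4}\,ds.$$
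Note that $0\leq p\leq2v\leq8$. By \eqref{eq-G}, $|N|\leq8$ and $|\nabla N|\leq C/y$. Using the first bound if $|z-w|\geq\frac12\Im z$ and the second one otherwise, we obtain
\begin{equation}
\label{eq-Kbound}
|K(z,w)|\leq\frac{C}{\Im z}.
\end{equation}
We define a second positive measure, on pairs $(z,t)\in\HH\times\R$, by
$$\int\phi\,d\nu_2=\int_1^M\sum_{z\in\ZZ(-i\rho)}p(z)\int_{E_{\rho}}\phi(z,t)\,dt\,d\rho.$$

\begin{proposition}
\label{prop-identity}
Let $\Psi\in C_c^{\infty}(\C,\C)$ be real on $\R$. Let
$$J_1(z,w)=\Re\big[\Psi(z)\Psi(w)\,q(z,w)\big],\qquad
J_2(z,t)=\Re\left[\Psi(z)\,\frac{\partial}{\partial t}\,\frac{\Psi(t)}{z-t}\right].$$
Then, the second integral being understood as an iterated integral,
\begin{equation}
\label{eq-identity}
\int J_1\,d\nu_1+\int J_2\,d\nu_2=2\,\Im\int\frac{\Psi_{\bar z}(z)}{\overline{G'(z)}}\,\Psi(w)K(z,w)\,d\nu_1.
\end{equation}
\end{proposition}

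Proof: We apply Stokes' theorem in each quadrant $Q_{\pm}$ to $S\,d\zeta$, where
$$S(\zeta)=\sum_{\substack{z,w\in\ZZ(\zeta)\\ z\neq w}}\Psi(z)\Psi(w)K(z,w).$$

{\em Regularity of $S$.} Let $B\subset\overline{\HH}$ be a closed half-disk centered at $0$ whose relative interior contains $\overline{\HH}\cap\operatorname{supp}\Psi$. Both $G$ and $G'$ tend to infinity at the points of $F$. So $G$ is proper on $B\setminus F$, and the set $V$ of its critical values on $B\setminus F$ is finite. If $\zeta_0\in\overline{Q_{\pm}}\setminus V$, then the points which contribute to $S(\zeta)$ for $\zeta$ near $\zeta_0$ are given by finitely many local inverses of $G$. Since $G$ maps $\R\setminus F$ into the coordinate axes, each local inverse stays on one side of $\R$ while $\zeta$ stays in $Q_{\pm}$. Therefore $S|_{Q_{\pm}}$ extends smoothly to $\overline{Q_{\pm}}\setminus V$. We call this extension $S_{\pm}$.

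Near $V$, the function $S$ is bounded, because $N$ is locally Lipschitz in $\overline{\HH}\setminus F$. For large $\zeta\in Q_{\pm}$, Point (1) of Proposition \ref{prop-fibers} gives
$$N(z_e)=\pm\left(\bar\zeta\,\Im(\zeta^{-2})-2i\Re(\zeta^{-1})\right)+O(|\zeta|^{-3}).$$
The leading term is the same for all points of the fiber, so $S=O(|\zeta|^{-3})$. Hence small circles about $V$ and large circles do not contribute in the limit.

\medskip

{\em The interior term.} By \eqref{eq-dbarN} and the symmetry of $K$,
$$\partial_{\bar\zeta}S=-i\sum\Psi(z)\Psi(w)\,q(z,w)+2\sum\frac{\Psi_{\bar z}(z)}{\overline{G'(z)}}\,\Psi(w)K(z,w).$$
This is integrable on $Q$. Indeed it is $O(|\zeta|^{-4})$ at infinity, and near $V$ we have $dA(\zeta)/|G'(z)|=|G'(z)|\,dA(z)$. Call $\mathcal E$ the right side of \eqref{eq-identity}. Stokes' theorem gives
\begin{equation}
\label{eq-stokes}
\sum_{\pm}\Re\int_{\partial Q_{\pm}}S_{\pm}\,d\zeta=\Re\left(2i\int_Q\partial_{\bar\zeta}S\,dA\right)=2\int J_1\,d\nu_1-2\mathcal E.
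\end{equation}

{\em The real axis.} As $\zeta$ tends to a real value, the points of the fiber tend to points of $\Omega$, since $\Im G<0$ in $\HH\cup\mathring E$. There $\Psi$ is real and $K$ is imaginary. So $\Re(S_{\pm}\,d\zeta)=0$ on the real axis.

\medskip

{\em The imaginary axis.} Let $-i\rho\notin V$. If $t\in B\cap\mathring E$ and $\sigma(t)=\rho$, then the local inverse of $G$ at $t$ satisfies
$$z(-i\rho+\xi)=t+\frac{i\xi}{\sigma'(t)}+O(\xi^2).$$
For small real $\xi$, this point is in $\HH$ if and only if $\xi\sigma'(t)>0$. So within $B$, the limit of the fiber from $Q_+$ consists of $\ZZ(-i\rho)$ and the right endpoints of the components of $E_{\rho}$. The limit from $Q_-$ consists of $\ZZ(-i\rho)$ and their left endpoints.

In the difference $S_+-S_-$, the pairs of points of $\ZZ(-i\rho)$ cancel. The pairs of real points contribute nothing, because $N=0$ on $\mathring E$. Only the mixed pairs remain, and
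$$(S_+-S_-)(-i\rho)=-2i\sum_{z\in\ZZ(-i\rho)}p(z)\,\Psi(z)\int_{E_{\rho}}\frac{\partial}{\partial t}\,\frac{\Psi(t)}{z-t}\,dt.$$
This vanishes unless $1<\rho<M$. The boundary of $Q_+$ runs along the imaginary axis with $\rho$ increasing and $d\zeta=-i\,d\rho$, and the boundary of $Q_-$ runs in the opposite direction. So the left side of \eqref{eq-stokes} is equal to $-2\int J_2\,d\nu_2$.
\cqfd

If we could take $\Psi=1$, the right side of \eqref{eq-identity} would vanish, and $J_1$ and $J_2$ would be non-negative by Lemma \ref{lemma-angle}. We approximate the constant $1$ by cut-off functions which are almost holomorphic along $\R$.

\subsection{Proof of Theorem \ref{th-height}}

Fix a smooth real function $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $R\geq2$, let
$$\theta(z)=\chi(y)\left(\chi(x)+iy\chi'(x)-\frac{y^2}{2}\chi''(x)\right),\qquad
\Theta(z)=\theta(z/R),\qquad\Psi=\Theta^2.$$
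Then $\Theta$ is real on $\R$, equal to $1$ in $D_R$ and supported in $D_{3R}$. With constants independent of $R$,
$$|\Theta|\leq C,\qquad|\nabla\Theta|\leq\frac CR,\qquad|\Im\Theta|\leq\frac{C|y|}{R},\qquad|\Psi_{\bar z}|\leq\frac{Cy^2}{R^3}.$$
We write $U_R=D_R\times D_R$. Both $J_1$ and $J_2$ vanish outside $U_{3R}$.

\begin{claim}
\label{claim-error}
The right side $\mathcal E_R$ of \eqref{eq-identity} tends to $0$ as $R\to\infty$.
\end{claim}

Proof: For each $z$, at most $CR$ points $w$ contribute, by Proposition \ref{prop-fibers}. We use \eqref{eq-Kbound}, the change of variable $\zeta=G(z)$ and \eqref{eq-integrals}:
$$|\mathcal E_R|\leq C\int_{\HH\cap D_{3R}}|G'|\,\frac{y^2}{R^3}\,\frac Ry\,dA\leq C\,\frac{\log R}{R}.$$
\cqfd

\begin{claim}
\label{claim-J1}
There is a function $\beta(z,w)$ such that $\int\beta^2d\nu_1\leq C$ and
$$J_1\geq\tfrac12|q|^2\,{\bf 1}_{U_R}-3\beta^2,\qquad J_1\geq-C|\beta|\,|q|.$$
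\end{claim}

Proof: Write $\Theta(z)\Theta(w)=\alpha+i\beta$. Since $\Re q=|q|^2$,
$$J_1\geq(\alpha^2-\beta^2)|q|^2-2|\alpha\beta|\,|q|.$$
Both inequalities follow, because $|q|\leq1$, $\alpha$ and $\beta$ are bounded, and $\alpha=1$ on $U_R$. Moreover, $\beta$ is supported in $U_{3R}$ and $|\beta|\leq C(\Im z+\Im w)/R$. By symmetry, Proposition \ref{prop-fibers} and \eqref{eq-integrals},
$$\int\beta^2d\nu_1\leq\frac{C}{R^2}\,R\int_{\HH\cap D_{3R}}y^2|G'|^2dA\leq C.$$
\cqfd

\begin{claim}
\label{claim-J2}
We have $\nu_2(U_{3R})\leq CR^2$. Let $k=1/|z-t|$. Then $\nu_2$-almost everywhere,
$$J_2\geq\tfrac14k^2\,{\bf 1}_{U_R}-\frac{C}{R^2},\qquad J_2\geq-\frac{Ck}{R}.$$
\end{claim}

Proof: The bound on $\nu_2$ follows from $p\leq8$ and Point (3) of Proposition \ref{prop-fibers}. Write $\Theta(z)=\alpha_1+i\beta_1$. Since $\Im z\leq|z-t|$, we have $|\beta_1|k\leq C/R$. By Lemma \ref{lemma-angle},
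$$J_2\geq\Theta(t)^2\left(\tfrac12\alpha_1^2-2|\alpha_1\beta_1|-\beta_1^2\right)k^2-\frac CR\,|\Theta(t)|\,(|\alpha_1|+|\beta_1|)\,k.$$
This implies $J_2\geq-Ck/R$. With $\tau=|\alpha_1\Theta(t)|\,k$, it also implies
$$J_2\geq\frac{\tau^2}{2}-\frac{C\tau}{R}-\frac{C}{R^2}\geq\frac{\tau^2}{4}-\frac{C'}{R^2},$$
and $\tau=k$ on $U_R$.
\cqfd

By Claim \ref{claim-J2}, the negative part of $J_2$ is integrable, so the iterated integral in \eqref{eq-identity} is a Lebesgue integral. We insert the first lower bounds of Claims \ref{claim-J1} and \ref{claim-J2} in \eqref{eq-identity} and obtain
$$\frac12\int_{U_R}|q|^2d\nu_1+\frac14\int_{U_R}k^2d\nu_2\leq C.$$
Hence $\int|q|^2d\nu_1$ and $\int k^2d\nu_2$ are finite.

We now use \eqref{eq-identity} a second time. On $U_R$ we have $J_1=|q|^2$, and $J_2\geq0$ by Lemma \ref{lemma-angle}. On the complement $U_R^c$, we use the second lower bounds and the Cauchy-Schwarz inequality. This gives
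$$\int_{U_R}|q|^2d\nu_1\leq\mathcal E_R+C\left(\int_{U_R^c}|q|^2d\nu_1\right)^{1/2}+C\left(\int_{U_R^c}k^2d\nu_2\right)^{1/2}.$$
The right side tends to $0$ as $R\to\infty$.
\cqfd

\section{Examples}
\label{section-examples}

Let $\gamma(w)=\log|w+\sqrt{w^2-1}|\geq0$ be the Green function of $\C\setminus[-1,1]$ with pole at infinity. For real $w$ with $|w|\to1^+$, we have $\gamma(w)\sim\sqrt{2(|w|-1)}$. Each function below is a classical solution, as one checks by expanding it at the points of $F$.

\subsection{The half-line}
\label{example1}
Let $u=2\Re\sqrt z$. Then $\Omega=(0,\infty)$ and $\lambda=0$.

\subsection{The complement of an interval}
\label{example2}
Let $u=\sqrt2\,\gamma(z)$. Then $\Omega=\R\setminus[-1,1]$ and $\lambda=0$.

\subsection{The interval}
\label{example3}
Let $u=\sqrt2\,\Re\sqrt{1-z^2}$. Then $\Omega=(-1,1)$ and $\lambda=\sqrt2$.

\subsection{The periodic row}
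\label{example4}
For $0<\alpha<\frac\pi2$, let
$$u=\sqrt{2\cot\alpha}\ \gamma\left(\frac{\cos z}{\cos\alpha}\right).$$
Then $\Omega=(-\alpha,\alpha)+\pi\Z$ and $\lambda=\sqrt{2\cot\alpha}$. The function
$$f(z)=\frac{2\cot\alpha\,\sin^2z}{\cos^2z-\cos^2\alpha}$$
has residue $1$ at $-\alpha$ and $-1$ at $\alpha$, as required. This is the periodic row of cracks of fracture mechanics, which goes back to H. M. Westergaard \cite{westergaard} and W. T. Koiter \cite{koiter}.

\begin{remark}
After suitable similarities, the periodic row converges to the example of Section \ref{example3} as $\alpha\to0$, and to the example of Section \ref{example2} as $\alpha\to\frac\pi2$.
\end{remark}

\section{Classification results}
\label{section-classification}

\begin{theorem}
\label{th-classification}
Let $u$ be a non-trivial solution in the sense of Definition \ref{def-solution}. Then up to similarity, $u$ is one of the following functions:
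\begin{itemize}
\item $2\Re\sqrt z$,
\item $\sqrt2\,\gamma(z)$,
\item $\sqrt2\,\Re\sqrt{1-z^2}$,
\item $\sqrt{2\cot\alpha}\ \gamma(\cos z/\cos\alpha)$, with $0<\alpha<\frac\pi2$.
\end{itemize}
In particular, $u$ is a classical solution.
\end{theorem}

Proof: By Proposition \ref{prop-unique}, it suffices to identify $\Omega$. If $\lambda=0$, then Theorem \ref{th-zero} gives one of the first two cases. Otherwise we scale so that $\lambda=1$. The components of $\Omega$ are bounded. If there is only one, we are in the third case.

Assume that there are at least two. By Theorem \ref{th-separation}, we can choose two consecutive components $(a,b)$ and $(a',b')$, and $b<a'$. Consider the holomorphic functions $z_a$ and $z_{a'}$ given by Proposition \ref{prop-fibers} on the connected open set $\{\zeta\in Q_+\,:\,|\zeta|>M\}$. By Theorem \ref{th-height}, the function $z_{a'}-z_a$ is real, so it is constant. Letting $\zeta\to\infty$, we see that the constant is $T=a'-a$. Thus $G(z+T)=G(z)$ on a non-empty open set, and the meromorphic function $f$ is $T$-periodic.

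The poles of $f$ with residue $1$ and $-1$ are the left and the right endpoints of the components of $\Omega$. Hence $\Omega+T=\Omega$, and $\Omega=(a,b)+T\Z$ with $b-a<T$. This is the fourth case.
\cqfd

\begin{theorem}
\label{th-serrin}
Let $\Omega\neq\R$ be a non-empty, locally finite union of open intervals with disjoint closures. Let $\lambda\geq0$ and $c>0$. Assume that there is a continuous function $g$ on $\R$, smooth and positive in $\Omega$, such that $g(s)/(1+s^2)$ is integrable and
$$\left\{\begin{array}{ll}
(-\Delta)^{1/2}g=\lambda&\mbox{ in $\Omega$,}\\
g=0&\mbox{ in $\R\setminus\Omega$,}\\
g(x)/\sqrt{|x-e|}\to c&\mbox{ as $x\to e$ in $\Omega$, for all $e\in\partial\Omega$.}
\end{array}\right.$$
\begin{itemize}
\item If $\lambda=0$, then $\Omega$ is a half-line or the complement of a compact interval.
\item If $\lambda>0$, then $\Omega$ is a bounded interval, or $\Omega=(a,b)+T\Z$ with $0<b-a<T$.
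\end{itemize}
\end{theorem}

Proof: Let $v$ be the Poisson extension of $g$ to $\HH$. On $\Omega$ we have $v_y=-(-\Delta)^{1/2}g=-\lambda$. So the function
$$u(x+iy)=\frac2c\,\big(\lambda|y|+v(x+i|y|)\big)$$
is harmonic across $\Omega$. It is a non-trivial classical solution, and its coefficient in \eqref{eq-poisson} is $2\lambda/c$. The conclusion follows from Proposition \ref{prop-hopf} and Theorem \ref{th-classification}.
\cqfd

\begin{remark}
The proof relies on complex analysis throughout. It does not apply to $(-\Delta)^s$ for $s\neq\frac12$.
\end{remark}

\end{document}
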